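\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sth}{\mathbb{S}^3}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Hidden symmetries and hyperbolicity are rare among knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a tangle whose presence in a hyperbolic knot prevents the complement from covering an orbifold with a rigid cusp. It follows that all but an exponentially small proportion of prime alternating knots have no hidden symmetries and are commensurable with no other knot. Beyond the alternating setting, hyperbolicity is itself exceptional: we prove that the proportion of hyperbolic knots among prime knots with at most $n$ crossings tends to $0$.
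\end{abstract}

\maketitle

\section{Introduction}

A cusp of an orientable hyperbolic $3$-orbifold is \emph{rigid} if its cross-section is one of
$$S^2(2,3,6),\quad S^2(3,3,3),\quad S^2(2,4,4).$$
Neumann and Reid \cite[\S 9]{NR} showed that a hyperbolic knot complement has hidden symmetries exactly when it covers an orbifold with a rigid cusp. The figure 8 knot and the two dodecahedral knots do so, as do four knots found by DeBlois, Gharagozlou and Hoffman \cite{DGH}. Hoffman \cite{Ho} studies which cusp types occur in such quotients. Here we ask how often they occur. Our arguments treat the three types alike and do not use the results of \cite{Ho}.

Hidden symmetries have been ruled out for non-arithmetic two-bridge knots \cite{RW}, for knots in which every twist region is very long \cite{HMW}, and in various Dehn filling families \cite{CDHMMW}. They are expected to be absent generically \cite{BBCW}. We prove this for alternating knots ordered by crossing number. Throughout, a knot is identified with its mirror image.

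\begin{thm}\label{thm:alt}
There is $\kappa<1$ such that, for all large $n$, all but a proportion $\kappa^n$ of the prime alternating knots with $n$ crossings are hyperbolic, have no hidden symmetries, and are commensurable with no other knot.
\end{thm}

The reason is a local obstruction, which places no condition on the rest of the diagram. Let $P(q_1,\dots,q_k)$ denote the pretzel tangle made of $k$ adjacent vertical columns with $q_1,\dots,q_k$ crossings.

\begin{thm}\label{thm:tangle}
There is an integer $q_0$ with the following property. Let $q_1,\dots,q_{145}\geq q_0$ be distinct. If a hyperbolic knot has a diagram containing $P(3,3,q_1,\dots,q_{145})$, then its complement covers no orbifold with a rigid cusp.
\end{thm}

To ask the same question of all prime knots, one must first know how many of them are hyperbolic. It was long conjectured that almost all are (see \cite{Adams,Mal}). Belousov and Malyutin \cite{BM} disproved this by showing that the proportion does not tend to $1$. We show that it tends to $0$.

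\begin{thm}\label{thm:prime}
Let $h_n$ and $p_n$ be the numbers of hyperbolic knots and of prime knots with at most $n$ crossings. Then
$$\lim_{n\to\infty} h_n/p_n=0 .$$
\end{thm}

Only polynomially many of these knots are torus knots, so almost every prime knot is a satellite. In particular, hyperbolic knots with hidden symmetries have density zero among all prime knots. Our methods do not settle the intermediate question, nor do they give a value for $q_0$.

\begin{question}
Does the proportion of knots with hidden symmetries among all hyperbolic knots with at most $n$ crossings tend to $0$?
\end{question}

The proofs all rest on comparing pairs of meridians. A rigid cusp forces nearby pairs to fall into few classes, whereas a typical diagram displays many.

\section{Background}\label{sect:background}

\subsection{Pairs of meridians}
Let $K$ be a hyperbolic knot with group $G\subset PSL(2,\C)$. Write $\ip{\cdot}{\cdot}$ for the determinant pairing on $\C^2$. The trace $2$ lift of a parabolic $x$ has the form $u\mapsto u+\ip{v}{u}v$ for a vector $v$ that is unique up to sign. If $x$ and $y$ have vectors $v$ and $w$, put
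$$\delta(x,y)=\ip{v}{w}^2=2-\operatorname{tr}(xy).$$
This vanishes exactly when $x$ and $y$ have the same fixed point, and it changes sign when one of them is inverted. Since $G$ has no elliptic elements, $\delta(x,y)\notin(0,4)$ for parabolics $x,y\in G$.

\subsection{Meridians and rigid cusps}

\begin{prop}\label{prop:few}
Suppose $\Sth\setminus K$ covers an orbifold with a rigid cusp. As $x$ and $y$ range over the meridians in $G$, of either orientation, $\delta(x,y)$ takes at most $144$ values with $0<|\delta|\leq 4.41$.
\end{prop}

\begin{proof}
Let $\Gamma\supset G$ be the orbifold group. It has the same parabolic fixed points as $G$. We may assume that $x^{\pm1}$ is $z\mapsto z+1$. The stabilizer $\Gamma_\infty$ contains a rotation of order $3$ or $4$. Conjugating $x$ by it shows that $\Gamma_\infty$ contains a lattice $\Lambda$ of translations of covolume at most $1$.

For a parabolic fixed point $\xi\in\C$, choose $\gamma_\xi\in G$ taking $\infty$ to $\xi$, and let $c_\xi$ be its lower left entry. A meridian $y$ fixing $\xi$ has $\delta(x,y)=\pm c_\xi^2$. If $\xi'=t(\xi)$ with $t\in\Lambda$, then $\gamma_\xi^{-1}t^{-1}\gamma_{\xi'}\in\Gamma_\infty$. Thus $c_{\xi'}^2/c_\xi^2$ lies in the rotation group of $\Gamma_\infty$. Each $\Lambda$-orbit therefore contributes at most $6$ values of $\delta$, all of the same modulus.

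Shimizu's lemma applied to $\gamma_\xi^{-1}\gamma_{\xi'}$ gives $|\xi-\xi'|\geq |c_\xi c_{\xi'}|^{-1}$ for $\xi\neq\xi'$. So the open disks of radius $1/8.82$ about the points with $|c_\xi|^2\leq4.41$ are disjoint. Each has area greater than $1/25$, so these points form at most $24$ orbits.
\end{proof}

\subsection{Meridians of a pretzel tangle}

\begin{lem}\label{lem:inj}
If a hyperbolic knot $K$ contains $P=P(3,3,q_1,\dots,q_k)$ with $k\geq2$ and all $q_i\geq2$, then the group of the subtangle $P(3,3)$ injects into $G$.
\end{lem}

\begin{proof}
The double branched cover of $K$ is irreducible. Write it as $S\cup W$, where $S$ covers $P$ and is Seifert fibered over a disk with $k+2$ singular fibers. It suffices to show that the vertical torus in $S$ covering the boundary of $P(3,3)$ is incompressible in $S\cup W$. This is clear if $\partial W$ is incompressible in $W$.

Otherwise $W$ has a solid torus summand, so $S\cup W$ has a Dehn filling of $S$ as a summand. No such filling is $\Sth$. By irreducibility, $S\cup W$ equals this filling and the slope is not the fiber. Our torus is then vertical with at least two singular fibers on each side, so it is incompressible.
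\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tangle}]
Consider a column of $q$ crossings and orient both strands downward. Its Wirtinger meridians can be numbered $m_0,\dots,m_{q+1}$ so that $m_{j+1}$ is the conjugate of $m_{j-1}$ by $m_j^{\pm1}$, with a fixed sign. The two ends on one side of the column carry $m_0,m_q$, and those on the other side carry $m_1,m_{q+1}$. With suitable signs, the vectors satisfy $\ip{v_j}{v_{j+1}}=z$ and $v_{j+1}=\pm zv_j-v_{j-1}$. Writing $\pm z=2\cos\theta$, we obtain
\begin{equation}\label{eq:column}
\delta(m_0,m_q)=\delta(m_1,m_{q+1})=z^2\left(\frac{\sin q\theta}{\sin\theta}\right)^2,
\end{equation}
where the last factor is read as $q^2$ if $\theta\in\pi\Z$. Adjacent columns share two arcs, with both orientations reversed. So \eqref{eq:column} has the same value $b$ for every column.

First, $b\neq0$. Otherwise each column has $z=0$ or $z^2\in(0,4)$, and the latter is impossible. All meridians of the tangle would then have a common fixed point, contrary to Lemma \ref{lem:inj}.

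Second, $|b|$ has a universal upper bound. The double of $P(3,3)$ is the pretzel link $(3,3,-3,-3)$, which is hyperbolic \cite{Oe}. Hence the exterior of $P(3,3)$, pared along its two meridional annuli, is acylindrical. By Thurston's compactness theorem \cite{Th2}, its discrete faithful representations with parabolic meridians form a compact set up to conjugacy. Lemma \ref{lem:inj} now gives the bound.

The right side of \eqref{eq:column} tends to infinity with $q$, uniformly for $|z|\geq2.1$. So if $q_0$ is large, the column with $q_i$ crossings has parameter $z_i$ with $0<|z_i^2|\leq4.41$.

Finally, suppose $z_i^2=z_j^2$ with $i\neq j$. We may use the same $\theta$ for both columns. Since $q_i\neq q_j$, we have $\theta\notin\pi\Z$, and \eqref{eq:column} gives
$$\sin((q_i-q_j)\theta)\,\sin((q_i+q_j)\theta)=0 .$$
Then $\theta$ is real and $z_i^2\in(0,4)$, which is impossible. Thus $z_1^2,\dots,z_{145}^2$ are distinct values of $\delta$, and Proposition \ref{prop:few} completes the proof.
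\end{proof}

\subsection{Counting alternating knots}
We adapt the pattern argument of Bender, Gao and Richmond \cite{BGR} to the description of flype classes given by Sundberg and Thistlethwaite \cite{ST}.

A \emph{shadow} is a tangle projection, with four fixed ends, obtained by deleting a crossing from a reduced prime link projection. A shadow is a single crossing, a maximal horizontal or vertical sum of shadows, or the result of substituting shadows for the vertices of a basic polyhedron with one vertex deleted. This description is unique. Call a shadow \emph{normal} if, recursively, the single crossings come last in every sum.

A flype moves a single crossing past other summands and turns them over, so each flype class contains exactly one normal shadow. By the flyping theorem \cite{MT}, a prime alternating knot with $n$ crossings gives rise to only polynomially many flype classes of shadows \cite{ST}.

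Among the normal shadows with $n$ crossings and no closed component, let $d_n$ count those whose strands join opposite corners. We call these \emph{diagonal}. Let $t_n$ count the rest, which are those that come from knots. Adding a crossing gives $d_n\leq t_{n+1}$ and $t_n\leq2d_{n+1}$. Substituting two diagonal shadows in the polyhedron $8^*$, with one vertex deleted, gives $d_md_n\leq t_{m+n+5}$. By Fekete's lemma, $t_n^{1/n}$ converges to some $\gamma$, and $1<\gamma<\infty$ by \cite{ES,Tu}. So there are $\gamma^{n+o(n)}$ prime alternating knots with $n$ crossings.

\begin{proof}[Proof of Theorem \ref{thm:alt}]
Take the tangle of Theorem \ref{thm:tangle} with all $q_i$ odd, and add a horizontal row of four crossings. Its shadow is diagonal. Substitute it at a vertex of $8^*$ with one vertex deleted, and substitute a suitable two-crossing clasp at another vertex, to obtain a normal diagonal shadow $\Pi$ that is not a sum. Say $\Pi$ has $k$ crossings.

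Suppose a reduced alternating diagram of a prime knot $K$ contains $\Pi$. Then $K$ is hyperbolic \cite{Me}, and it has no hidden symmetries by Theorem \ref{thm:tangle}. However $K$ is oriented, either the row of four crossings or the first column has oppositely oriented strands. Two consecutive bigons there are Seifert circles. The edge joining them in the Seifert graph is non-separating and is parallel to no other edge. So the reduced Seifert graph is not a tree, and the Seifert surface of the diagram is not a fiber \cite{Fu}. That surface has minimal genus, so $K$ is not fibered. A non-fibered hyperbolic knot without hidden symmetries is commensurable with no other knot \cite{BBCW}.

It remains to show that the shadows counted by $t_n$ in whose recursive description $\Pi$ does not occur have growth rate less than $\gamma$. Call a crossing \emph{leading} if it is the first single crossing of a sum, or if it occupies a polyhedral vertex by itself. A shadow with at most $\eta n$ leading crossings arises from one with at most $2\eta n$ crossings by lengthening rows of single crossings. For small $\eta>0$ there are therefore $O(\gamma^{n/2})$ such shadows.

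Let $b_n$ count the remaining shadows that avoid $\Pi$. Replace $s=\lfloor\epsilon n\rfloor$ of the leading crossings of one of them by $\Pi$, where $0<\epsilon<\eta$. The result is normal and comes from a knot. Its only occurrences of $\Pi$ are the inserted ones, so it determines the original shadow and the chosen crossings. Hence $b_n(\eta/\epsilon)^s\leq t_{n+s(k-1)}$, and
$$\limsup b_n^{1/n}\leq\gamma\,(\gamma^{k}\epsilon/\eta)^{\epsilon}.$$
This is less than $\gamma$ when $\epsilon$ is small.
\end{proof}

\section{Non-alternating knots}\label{sect:prime}

To prove Theorem \ref{thm:prime}, we turn one hyperbolic knot into many prime satellite knots, each of which remembers its source up to bounded ambiguity. The idea of making a satellite by a local insertion comes from \cite{Mal,BM}. We need two further steps. The first shows that most diagrams offer many inequivalent places to insert. The second pays for the extra crossings by erasing a bounded part of the diagram.

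We will use the bound $p_n\geq c\,2^n$, valid for some $c>0$ and all large $n$ \cite{ES}.

\subsection{Two small families of knots}
Fix an oriented minimal diagram of each hyperbolic knot $K$. Each edge $e$ of its $4$-valent projection has a Wirtinger meridian $x_e\in G$. Choose vectors $v_e$ for these, taking equal vectors for equal meridians. Then $\ip{v_e}{v_f}=0$ exactly when $x_e=x_f$. A crossing is \emph{active} if its four meridians are not all equal.

\begin{lem}\label{lem:active}
There is a constant $C_0$ such that at most $C_0^{\,k}$ hyperbolic knots have at most $k$ active crossings.
\end{lem}

\begin{proof}
Group the edges into clusters connected through inactive crossings. Then $G$ has a presentation with one generator for each cluster and the Wirtinger relations at the active crossings. Shrinking each cluster to a point gives a connected plane map with at most $4k$ edges. This map, with over/under and orientation labels, determines the presentation. There are only exponentially many such labelled maps \cite{Tu}, and a hyperbolic knot is determined by its group.
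\end{proof}

Define a triangulation $\Theta$ of the projection sphere whose vertices are the midpoints of the edges of the diagram. Around each crossing draw the quadrilateral joining its four edges, together with the diagonal joining the two under-edges. Collapse any resulting bigons, and triangulate the remaining polygons by zigzags. Every vertex has valence at most $10$, and a diagram with at most $n$ crossings gives at most $4n$ triangles.

Let $N\subset PSL(2,\C)$ be the group of elements that normalize $G$ and preserve its conjugacy class of oriented meridians. A \emph{type} of $K$ is the $N$-conjugacy class of an ordered pair $(x_e,x_f)$, where $e$ and $f$ are adjacent in $\Theta$ and $x_e\neq x_f$. The coordinates in the next proof are akin to the labels of Thistlethwaite and Tsvietkova \cite{TT}.

\begin{lem}\label{lem:types}
For fixed $m$, there are $O(n^{m^6})$ hyperbolic knots with at most $n$ crossings and at most $m$ types.
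\end{lem}

\begin{proof}
We use local rigidity: a representation of $G$ near the inclusion, with parabolic meridians, is conjugate to the inclusion \cite[Chapter 5]{Th1}.

Let $Z$ be the union of the closed cells of $\Theta$ whose vertices all carry the same meridian. It contains every vertex. Its complement $U$ is connected. Indeed, otherwise some component of $Z$ separates the sphere. Conjugate the meridians in one of its complementary regions by a small parabolic that commutes with the meridian of that component. This preserves the Wirtinger relations but changes $\delta(x_e,x_f)$ for some $e,f$ in different regions, contradicting rigidity.

We may assume there are exactly $m$ types. Choose $\lambda_1,\dots,\lambda_m\in\C^*$ so that $\ip{v_e}{v_f}=\pm\lambda_i$ when $(x_e,x_f)$ has the $i$th type. The point $\lambda\in(\C^*)^m$ satisfies two kinds of equations.
\begin{enumerate}
\item All true equations of the form $\lambda_i=\pm\lambda_j$ or $\lambda_i=\pm\lambda_j^2$.
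\item One equation for each component of $Z$. Normalize its vector to be $v=(1,0)$, and list the edges of $\Theta$ leaving it in cyclic order. If $e$ and $f$ are the far ends of consecutive edges, the fixed points of $x_e$ and $x_f$ differ by
$$\frac{\ip{v_e}{v_f}}{\ip{v}{v_e}\ip{v}{v_f}}.$$
The equation says that these differences sum to zero.
\end{enumerate}

We claim that $\lambda$ is an isolated solution. Let $\lambda'$ be a nearby one, and keep all signs as before. For each triangle not in $Z$, $\lambda'$ prescribes the pairings of three vectors, two of which we take equal if the triangle has an edge in $Z$. This determines the vectors up to a unique element of $SL(2,\C)$. Develop these triples over $U$. The equations (2) say that the holonomy around each component of $Z$ is trivial. Since $U$ is planar, we obtain vectors $v'_e$ near $v_e$, constant on components of $Z$, with the prescribed pairings.

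At an active crossing with over-edges $1,3$ and under-edges $2,4$, we have
$$v_3=v_1,\qquad v_4=\pm\bigl(v_2\pm\ip{v_1}{v_2}v_1\bigr).$$
The vector $v_4$ is determined by its pairings with $v_1,v_2$, and $v_3$ by its pairings with $v_2,v_4$. So the equations (1) force the same relations on the $v'_e$. Thus the $v'_e$ define a representation of $G$. By rigidity $(\lambda'_i)^2=\lambda_i^2$, so $\lambda'=\lambda$. This proves the claim.

The equations (2) are linear in the $m^3$ monomials $\lambda_i/(\lambda_j\lambda_k)$, with integer coefficients of size at most $4n$. At most $m^3$ of them are independent. So there are $O(n^{m^6})$ possible systems, and by B\'ezout's theorem each has boundedly many isolated solutions.

It remains to bound the number of knots with a given $\lambda$. For distinct oriented meridians $x,y$, let $F(x,y)\in PSL(2,\C)$ be the unique element that conjugates $z\mapsto z+1$ to $x$ and takes $0$ to the fixed point of $y$. For edges $ef$ and triangles $efg$ of $\Theta$, consider those of the matrices
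$$F(x_e,x_f)^{-1}F(x_f,x_e),\qquad F(x_e,x_f)^{-1}F(x_e,x_g)$$
that are defined. They belong to a list of bounded length determined by $\lambda$. Form the graph whose vertices are the types and whose edges are labelled by these matrices, omitting repetitions. Add a loop labelled $z\mapsto z+1$ at each vertex. There are boundedly many such graphs.

Conjugate $G$ so that one $F(x_e,x_f)$ is the identity. Let $H$ be the group of products along closed paths based at its type. Since $F$ is $N$-equivariant, $H\subset N$. Since $U$ is connected, $H$ contains every Wirtinger meridian. So $G$ is the normal closure of $z\mapsto z+1$ in $H$, and the graph determines $K$.
\end{proof}

\subsection{A marker tangle}
We regard a knot or tangle as an orbifold with cone angle $\pi$ along its strands. A compact irreducible orientable $3$-orbifold has a \emph{characteristic family}, unique up to isotopy. This is a minimal family of incompressible Euclidean $2$-suborbifolds cutting it into Seifert fibered and atoroidal pieces \cite{BS}. In our setting its members are tori and Conway spheres.

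Embed a nontrivial knot exterior $X$ in the interior of a ball $B$. By Myers's theorem \cite{My}, any pair of disjoint proper arcs in $B\setminus\operatorname{int}X$ with ends on $\partial B$ is homotopic rel ends to a pair whose exterior is irreducible, boundary irreducible, atoroidal and anannular. Choose such a pair so that, in the homology of its exterior, the meridian of $X$ is twice the meridian of the first arc. Call the resulting tangle $T\subset B$ the \emph{marker}.

As an orbifold, $T$ is irreducible with incompressible boundary. Its homeomorphisms induce only finitely many mapping classes of the four-punctured sphere. Indeed, they preserve the rational longitude of the double branched cover. If there were infinitely many, a nontrivial power of a Dehn twist of the boundary torus would extend over that cover, forcing the torus to compress \cite{Mc}.

The characteristic piece of $T$ adjacent to $\partial B$ has another boundary component, so it has at most one fiber slope on $\partial B$. For each of the three ways to pair four ends, fix two diagrams of tangles homeomorphic to $T$ with that pairing. If there is a fiber slope, choose the two so that their fiber slopes differ. Let $c_0$ bound the numbers of crossings of these six diagrams.

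\subsection{Erasing part of a diagram}\label{sub:erase}
Let $\Sigma$ be a compact connected planar surface with $w$ marked boundary points, a positive even number on each boundary circle. We need a graph $\Delta\subset\Sigma$ with at most $C_1w$ vertices, for an absolute constant $C_1$, such that:
\begin{itemize}
\item $\Delta$ is a $3$-connected plane graph;
\item the boundary circles lie in distinct faces, no two of which share an edge;
\item after disjoint legs are added from $\Delta$ to the marked points, every vertex has valence $4$.
\end{itemize}
The faces containing no boundary circle will be called \emph{inner}.

To build $\Delta$, take a simplicial triangulation of the sphere with $O(w)$ vertices, including one of sufficiently high valence for each boundary circle. Start from its medial graph, which is $4$-valent and $3$-connected. Join the marked points in consecutive pairs by arcs, each passing around its own vertex of the medial graph and crossing the four edges there. This preserves $3$-connectivity.

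Choose $\epsilon>0$ so small that $C_0^{\,2\epsilon}<2$ and that $1\leq w\leq\epsilon r$ implies
\begin{equation}\label{eq:save}
(C_1w+1)c_0+2\leq r .
\end{equation}
By the planar separator theorem \cite{LT}, there is an $R$ with the following property. In any knot projection with at most $n$ crossings, one can cut at most $\epsilon^2n$ edges so that each remaining component has at most $R$ crossings. Call a component with $r$ crossings and $w$ cut ends \emph{efficient} if $w\leq\epsilon r$. The other components contain at most $2\epsilon n$ crossings in total.

By Lemma \ref{lem:active}, all but $o(2^n)$ hyperbolic knots with at most $n$ crossings have more than $R$ crossings and have an efficient component containing an active crossing. For each such $K$, fix one such component. Let $\Sigma$ be its regular neighborhood in the projection sphere, together with those complementary disks that contain no cut end. Choose $\Delta$ depending only on $\Sigma$ and its marked points.

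A \emph{site} is an edge $ef$ of $\Theta$ with $x_e\neq x_f$ such that neither $e$ nor $f$ is incident to a crossing in $\Sigma$. All but at most $80R$ types occur at sites. A site gives an arc $\alpha$ from $K$ to itself, running just above the diagram and missing the thickened surface $\Sigma\times I$.

Given a site, replace the part of $K$ in $\Sigma\times I$ by $\Delta$ and its legs, and contract $\alpha$ to a vertex. The contraction creates at most two crossings. The result is a connected $4$-valent spatial graph $Y$. Its exterior $E(Y)$ is irreducible, and the meridian $m_a$ of each edge $a$ has infinite order in $H_1(E(Y))$. The inner faces of $\Delta$ are properly embedded disks in $E(Y)$. Let $\Omega$ be the orbifold obtained by removing a ball around each vertex of $Y$.

\begin{lem}\label{lem:irr}
The orbifold $\Omega$ is irreducible and has incompressible boundary.
\end{lem}

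\begin{proof}
Since $Y$ is connected and $4$-valent, for irreducibility we need only consider a sphere $S$ meeting the edges of $Y$ in two points. All vertices of $\Delta$ lie on one side of $S$, by $3$-connectivity. We claim that the other side contains no vertex and meets $Y$ in an unknotted arc.

If one of the two points lies on an edge of $\Delta$, then both lie on that edge. The arc between them is unknotted, because the edge borders an inner face.

Otherwise $S$ meets the inner faces in circles. None of these separates the two points, as meridians are homologically nontrivial. So we may isotope $S$ off the faces, and hence off $\Sigma\times I$. Now $S$ meets $K$ twice. Since $K$ is prime, one side of $S$ meets $K$ in an unknotted arc, and the group of that side is generated by one meridian. That side contains neither an active crossing of $\Sigma$ nor $\alpha$. This proves the claim.

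A compressing disk for the sphere around a vertex would give two spheres, each meeting $Y$ twice and together enclosing all other vertices. One of them would separate that vertex from a vertex of $\Delta$, contrary to the claim.
\end{proof}

Now fill each vertex ball with one of the six marker diagrams. Choose the pairings along an Euler circuit of $Y$, so that the result is a knot $K_\alpha$. The characteristic piece of $\Omega$ adjacent to a vertex ball has another boundary component, so it has at most one fiber slope there. Choose each marker so that the fiber slopes do not match.

By Lemma \ref{lem:irr}, $K_\alpha$ is prime, and the boundary of each inserted marker belongs to its characteristic family. By \eqref{eq:save}, $K_\alpha$ has at most $n$ crossings.

\subsection{Recovering the hyperbolic knot}

\begin{lem}\label{lem:recover}
There is a constant $C_2$, independent of $n$, such that a given knot arises as $K_\alpha$ from at most $C_2$ homeomorphism classes of triples $(\Sth,K,\alpha)$.
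\end{lem}

\begin{proof}
Fix one way of obtaining the knot. Let $B'$ be a ball, bounded by a characteristic sphere, that meets the knot in a copy of $T$. We first show that $\partial B'$ lies in one of the inserted marker balls.

The ball $B'$ cannot strictly contain an inserted marker, since it would then contain too many characteristic surfaces. So if $\partial B'$ lies in the interior of $\Omega$, then $B'\subset\Omega$. In that case $E(Y)$ contains a copy $X'$ of $X$ whose meridian is homologous to $\pm2m_a$ for some edge $a$. This class is nonzero, so $\partial X'$ is incompressible in $E(Y)$. We may therefore isotope $X'$ off the inner faces.

It follows that $a$ is not an edge of $\Delta$, since then $m_a$ would have nonzero intersection number with an inner face. Now $X'$ misses $K$, and $K$ runs once along $a$. So $K$ has winding number $2$ in the knotted solid torus $\Sth\setminus\operatorname{int}X'$. This contradicts the hyperbolicity of $K$.

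The number of inserted markers is bounded in terms of $R$, so there are boundedly many such balls $B'$ up to isotopy. Any way of obtaining the knot therefore specifies one of boundedly many sets of the following data:
\begin{itemize}
\item the surface $\Sigma$ with the erased diagram, and the marker diagram used at each vertex;
\item the ball corresponding to each vertex;
\item the identification of each boundary sphere with that of its marker diagram, up to isotopy.
\end{itemize}

We check that these data determine $(\Sth,K,\alpha)$. They determine $Y$. They also determine the boundary curve of each inner face on $\partial E(Y)$, up to twisting $k_a$ times around each edge $a$ of that face. The curve must be null-homologous. Now $\sum k_am_a=0$ in $H_1(E(Y))$ only if $(k_a)$ is the coboundary of a function on the vertices. A $3$-connected plane graph stays connected when the edges of one face are deleted, so this forces every $k_a$ to vanish. Hence the curves are determined.

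Since $E(Y)$ is irreducible, the disks they bound are determined up to isotopy. We have thus recovered the embedding of $\Sigma\times I$. Restoring the erased diagram there, and the trivial tangle with core $\alpha$ at the remaining vertex, recovers $K$ and $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prime}]
Fix $m>80R$. By Lemma \ref{lem:types} and \S\ref{sub:erase}, all but $o(2^n)$ hyperbolic knots $K$ with at most $n$ crossings have at least $m-80R$ types occurring at sites.

The arc $\alpha$ determines the unordered pair $\{x_e,x_f\}$ up to conjugacy, and $N$ has index at most $4$ in the normalizer of $G$ in the full isometry group. By Mostow rigidity, at most $8$ types give the same homeomorphism class of $(\Sth,K,\alpha)$. Every $K_\alpha$ is prime and has at most $n$ crossings, so Lemma \ref{lem:recover} gives
$$(m-80R)\bigl(h_n-o(2^n)\bigr)\leq 8C_2\,p_n .$$
Since $p_n\geq c\,2^n$, we conclude that $\limsup h_n/p_n\leq 8C_2/(m-80R)$. The constants $R$ and $C_2$ do not depend on $m$, and letting $m\to\infty$ proves the theorem.
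\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} C. Adams, \emph{The Knot Book}, Freeman, 1994.

\bibitem{BM} Y. Belousov and A. Malyutin, \emph{Hyperbolic knots are not generic}, arXiv:1908.06187.

\bibitem{BGR} E. Bender, Z. Gao and L. B. Richmond, \emph{Submaps of maps. I. General 0--1 laws}, J. Combin. Theory Ser. B 55 (1992).

\bibitem{BBCW} M. Boileau, S. Boyer, R. Cebanu and G. Walsh, \emph{Knot commensurability and the Berge conjecture}, Geom. Topol. 16 (2012).

\bibitem{BS} F. Bonahon and L. Siebenmann, \emph{The characteristic toric splitting of irreducible compact 3-orbifolds}, Math. Ann. 278 (1987).

\bibitem{CDHMMW} E. Chesebro, J. DeBlois, N. Hoffman, C. Millichap, P. Mondal and W. Worden, \emph{Dehn surgery and hyperbolic knot complements without hidden symmetries}, arXiv:2009.14765.

\bibitem{DGH} J. DeBlois, A. Gharagozlou and N. Hoffman, \emph{Knot complements decomposing into prisms}, arXiv:2507.01263.

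\bibitem{ES} C. Ernst and D. Sumners, \emph{The growth of the number of prime knots}, Math. Proc. Cambridge Philos. Soc. 102 (1987).

\bibitem{Fu} D. Futer, \emph{Fiber detection for state surfaces}, Algebr. Geom. Topol. 13 (2013).

\bibitem{Ho} N. Hoffman, \emph{Cusp types of quotients of hyperbolic knot complements}, arXiv:2001.05066.

\bibitem{HMW} N. Hoffman, C. Millichap and W. Worden, \emph{Symmetries and hidden symmetries of $(\epsilon,d_L)$-twisted knot complements}, arXiv:1909.10571.

\bibitem{LT} R. Lipton and R. Tarjan, \emph{Applications of a planar separator theorem}, SIAM J. Comput. 9 (1980).

\bibitem{Mal} A. Malyutin, \emph{On the question of genericity of hyperbolic knots}, Int. Math. Res. Not. (2020).

\bibitem{Mc} D. McCullough, \emph{Homeomorphisms which are Dehn twists on the boundary}, Algebr. Geom. Topol. 6 (2006).

\bibitem{Me} W. Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology 23 (1984).

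\bibitem{MT} W. Menasco and M. Thistlethwaite, \emph{The classification of alternating links}, Ann. of Math. 138 (1993).

\bibitem{My} R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. 49 (1993).

\bibitem{NR} W. Neumann and A. Reid, \emph{Arithmetic of hyperbolic manifolds}, Topology '90, de Gruyter, 1992.

\bibitem{Oe} U. Oertel, \emph{Closed incompressible surfaces in complements of star links}, Pacific J. Math. 111 (1984).

\bibitem{RW} A. Reid and G. Walsh, \emph{Commensurability classes of 2-bridge knot complements}, Algebr. Geom. Topol. 8 (2008).

\bibitem{ST} C. Sundberg and M. Thistlethwaite, \emph{The rate of growth of the number of prime alternating links and tangles}, Pacific J. Math. 182 (1998).

\bibitem{TT} M. Thistlethwaite and A. Tsvietkova, \emph{An alternative approach to hyperbolic structures on link complements}, Algebr. Geom. Topol. 14 (2014).

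\bibitem{Th1} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem{Th2} W. Thurston, \emph{Hyperbolic structures on 3-manifolds I: Deformation of acylindrical manifolds}, Ann. of Math. 124 (1986).

\bibitem{Tu} W. Tutte, \emph{A census of planar maps}, Canad. J. Math. 15 (1963).

\end{thebibliography}

\end{document}
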